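\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sM}{\mathcal M}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\Teich}{\mathrm{Teich}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\db}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}

\begin{document}
\title[A converse to the $\lambda$-lemma]{A converse to the $\lambda$-lemma and the complex geometry of stable components}
\author{Claude}
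\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a rational map of degree $d\geq2$. We show that every first order deformation of $f$ with bounded quasiconformal distortion on the Julia set is tangent to a stable holomorphic disc of definite radius. The radius is locally uniform in $f$, and depends only on $d$ if the Julia set is connected. It follows that every stable component is complete Kobayashi hyperbolic, and that its Kobayashi metric is comparable to the Teichm\"uller metric of the Julia set. On hyperbolic components with connected Julia sets, the Carath\'eodory, Kobayashi, Bergman, K\"ahler--Einstein and Teichm\"uller metrics are complete and equivalent, with constants depending only on $d$. A hyperbolic component is Carath\'eodory complete, or hyperconvex, exactly when its Julia sets are connected.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Stable components and the Teichm\"uller norm of the Julia set}
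Let $\Rat_d$ be the space of rational maps of degree $d\geq2$, and $\sM_d$ its quotient by conjugation. A holomorphic family of rational maps is \emph{stable} if its Julia set moves holomorphically near every parameter; see \cite{MSS} and \cite[Theorem 4.2]{Mc94}. A map is stable if some neighborhood of it in $\Rat_d$ is a stable family. The stable maps form a dense open set, whose components include the hyperbolic components. These are the deformation spaces of complex dynamics. For a generic stable map $f$, the moduli space $\sM_f$ of McMullen and Sullivan \cite{MS} is a dense open subset of one of them.

Their classical model is the Teichm\"uller space of a Riemann surface. Its Kobayashi metric is the Teichm\"uller metric (Royden \cite{Roy}). It is Carath\'eodory complete (Earle \cite{Ear}) and hyperconvex (Krushkal \cite{Kru}), and its invariant metrics are equivalent (Liu--Sun--Yau \cite{LSY}, Yeung \cite{Yeu}).

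For stable components the known results are qualitative. DeMarco \cite{DeM} proved that they are pseudoconvex. Milnor \cite{Mil} determined the topology of the hyperbolic components with connected Julia sets. Cabrera and Makienko \cite{CM} studied a complete Teichm\"uller distance on deformations of neighborhoods of the Julia set. Ji and Xie \cite{JX} proved that bounded holomorphic functions separate the points of a stable component, and of $\sM_f$ when $f$ is not flexible Latt\`es, as McMullen \cite{Mc87} had conjectured. Their functions are algebraic, and give neither completeness nor the size of the invariant metrics near the boundary. In this paper we determine these metrics up to a constant.

We need three definitions. Let $J$ and $\Om$ be the Julia set and the Fatou set of $f$. A tangent vector $v\in T_f\Rat_d$ is a holomorphic section of $f^*T\P^1$. A continuous vector field $\xi$ is \emph{quasiconformal} if $\db\xi\in L^\infty$. Consider the linearized conjugacy equation
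\begin{equation}\label{eq}
\xi\circ f-df\cdot\xi=v.
\end{equation}
The \emph{Teichm\"uller norm} of $v$ is
$$\|v\|_f:=\inf\{\|\db\xi\|_\infty:\ \xi\text{ is quasiconformal on }\P^1\text{ and solves \eqref{eq} on }J\}.$$
It may be infinite, and it vanishes exactly on the vectors tangent to the conjugacy class. The $\lambda$-lemma, in the form of S{\l}odkowski \cite{Slo}, shows that the derivative at $0$ of a stable family over the unit disc has norm at most $1$.

Next, let $s(f)$ be the infimum of the hyperbolic lengths of the homotopically non-trivial loops in $\Om$. Thus $s(f)=\infty$ when $J$ is connected. The function $s$ has a positive lower bound on each compact subset of $\Rat_d$ (Lemma \ref{systole}).

Finally, we remove the orbifold points of $\sM_d$. Let $\sM_d^*$ be the set of maps with $d+1$ distinct fixed points, together with an ordering of these points which begins with $0,1,\infty$. It is a complex manifold of dimension $2d-2$, transverse to the conjugacy classes. A stable map has simple fixed points, since otherwise all maps in $\Rat_d$ would have an indifferent fixed point. A \emph{marked} stable or hyperbolic component is a component of the corresponding locus in $\sM_d^*$. Its quotient by a finite group is a component of that locus in $\sM_d$.

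\subsection{Main results}
Our main theorem is a converse to the $\lambda$-lemma. It applies to every rational map. We write $\D^n_c:=\{t\in\C^n:|t|<c\}$, where $|t|:=\max|t_i|$.

\begin{thm}\label{main1}
For $d\geq2$ and $\sigma>0$ there is $c=c(d,\sigma)>0$ with the following property. Let $f\in\Rat_d$ satisfy $s(f)\geq\sigma$, and let $v_1,\dots,v_n\in T_f\Rat_d$, $n\leq2d+1$, satisfy $\|v_i\|_f\leq1$. Then there is a stable family $(f_t)_{t\in\D^n_c}$ with $f_0=f$ and $\partial f_t/\partial t_i|_{t=0}=v_i$ for all $i$.
\end{thm}

In particular $f$ is stable if and only if $\|v\|_f<\infty$ for all $v$. Note that $c$ does not tend to zero when $f$ approaches the bifurcation locus.

Let $\gamma_X\leq\kappa_X$ be the infinitesimal Carath\'eodory and Kobayashi metrics of a complex manifold $X$, normalized to be $|dt|$ at the center of the unit disc. The next result does not assume density of hyperbolicity.

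\begin{thm}\label{main2}
Every marked stable component $U$ is complete Kobayashi hyperbolic. Let $\tilde U$ be its universal cover. If $f\in U$ and $s(f)\geq\sigma$, then for all $v\in T_fU$,
$$\|v\|_f\leq\kappa_U(v)\leq C\|v\|_f,\qquad \gamma_{\tilde U}(v)\geq C^{-1}\|v\|_f,$$
where $C$ depends only on $d$ and $\sigma$.
\end{thm}

For hyperbolic components with connected Julia sets we obtain counterparts of all the classical theorems quoted above. Recall that a space is \emph{hyperconvex} if it has a continuous plurisubharmonic function $u<0$ such that $\{u\leq-\ep\}$ is compact for every $\ep>0$.

\begin{thm}\label{main3}
Let $H$ be a marked hyperbolic component with connected Julia sets. Then the closed Carath\'eodory balls of $H$ are compact, $H$ is Stein and hyperconvex, and it has a complete K\"ahler--Einstein metric with Ricci curvature $-1$. The Carath\'eodory, Kobayashi, Bergman and K\"ahler--Einstein metrics all lie between $C^{-1}\|\cdot\|_f$ and $C\|\cdot\|_f$, where $C$ depends only on $d$.
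\end{thm}

The connectedness hypothesis is necessary.

\begin{thm}\label{main4}
For a marked hyperbolic component $H$, the following are equivalent.
\begin{enumerate}
\item[(i)] The Julia sets of the maps in $H$ are connected.
\item[(ii)] The Carath\'eodory distance of $H$ is complete.
\item[(iii)] $H$ is hyperconvex.
\item[(iv)] The metrics $\gamma_H$ and $\kappa_H$ are equivalent.
\end{enumerate}
The equivalence of {\rm(i)--(iii)} also holds for hyperbolic components of $\sM_d$.
\end{thm}

\begin{rem}
Let $f$ be hyperbolic, with connected Julia set, simple critical points and no critical orbit relation. By \cite{MS}, $\sM_f$ is obtained from the hyperbolic component of $f$ by removing a closed countable union of hypersurfaces. Bounded holomorphic functions extend across such a set. Hence the Carath\'eodory completion of $\sM_f$ is the whole hyperbolic component.
\end{rem}

We do not know whether the dependence on $\sigma$ is needed in Theorem \ref{main1}.

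Let us outline the proof of Theorem \ref{main1}. If $\xi$ solved \eqref{eq} on the whole sphere, then $\db\xi$ would be invariant and it would suffice to integrate it, as in \cite{MS,Ast}. In general there is no such solution, because critical orbit relations in $\Om$ may change without affecting $J$. Moreover an orbit may linger arbitrarily long near an almost indifferent cycle, so that errors could accumulate.

We extend $\xi|_J$ harmonically to $\Om$. A Bochner inequality shows that the integral of the error in \eqref{eq} is bounded in terms of the loss of hyperbolic area under $f$, which is at most $2\pi(2d-2)$. So the error is summable along an orbit until the orbit nearly returns to itself. The nearly recurrent points form a ``thin part''. There $f$ is injective, and we remove the error by pushing forward. Elsewhere we remove it by pulling back, as in the infinitesimal pullback argument of \cite{ALM}. What remains lies in a bounded number of discs of definite size around the critical points, and is absorbed by a surgery.

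The area estimate uses Heins' method \cite{Hei}; see \cite{Ye} for another recent use of hyperbolic area on the Fatou set. The passage to the Bergman and K\"ahler--Einstein metrics follows \cite{LSY,Yeu}, with Theorem \ref{main1} in place of the Ahlfors--Weill section. For Theorem \ref{main4} we use the wringing deformation of Branner and Hubbard \cite{BH}; compare Makienko's work \cite{Mak} on unbounded components.

\subsection{Structure of the paper}
Section \ref{2} estimates the harmonic extension, and Section \ref{3} treats the thin part. Theorem \ref{main1} is proved in Section \ref{4}, Theorem \ref{main2} in Section \ref{5}, and Theorems \ref{main3} and \ref{main4} in Section \ref{6}.

\section{Harmonic vector fields on the Fatou set}\label{2}
In Sections \ref{2}--\ref{4} we fix $f$ with $s(f)\geq\sigma$, where we may assume $\sigma\leq1$. The letters $c$ and $C$ denote positive constants depending only on $d$ and $\sigma$, which may change from line to line.

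We give $\Om$ the hyperbolic metric $\rho$ of curvature $-1$. Distances, balls $B(z,x)$, the area $dA$, the Laplacian $\Delta$ and norms $|\cdot|$ refer to this metric. Points of different components are at infinite distance. Balls of radius at most $\sigma/2$ are embedded discs. By the Schwarz lemma, $|df|\leq1$. Put
$$\delta:=1-|df|^2,$$
and let $\sC$ be the set of critical points in $\Om$. For a vector field $X$ we write $f^*X:=(df)^{-1}X\circ f$.

We will use the following case of \cite[Theorem A]{Ast}.

\begin{lem}\label{astorg}
A quasiconformal field $\zeta$ on $\P^1$ which vanishes on $J$ satisfies $|\zeta|\leq4\|\db\zeta\|_\infty$ on $\Om$, and $\db\zeta=0$ almost everywhere on $J$. Conversely, if $\zeta$ is a continuous field on $\Om$ with $|\zeta|$ and $\db\zeta$ bounded, then its extension by zero is quasiconformal on $\P^1$.
\end{lem}

\begin{lem}\label{area}
\begin{enumerate}
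\item[(i)] We have $|\nabla\delta|\leq2\delta$ and $\int_\Om\delta\,dA\leq2\pi(2d-2)$.
\item[(ii)] Every point of $\Om$ is within distance $C$ of a ball of radius $1/4$ on which $\delta\leq1/2$.
\item[(iii)] For $x>0$ there is $c_x>0$, depending only on $d,\sigma,x$, such that if $\dist(z,\sC)\geq x$, then $|df|(z)\geq c_x$ and $f$ is injective on $B(z,c_x)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Lift $f$ to $\tilde f:(\D,0)\to(\D,0)$, using universal covers centered at $z$ and $f(z)$. The Schwarz--Pick lemma for $\tilde f(w)/w$ gives
\begin{equation}\label{second}
|\tilde f''(0)|\leq2\delta(z).
\end{equation}
This implies the gradient bound.

Let $V$ be a Fatou component with Green function $G_V$. Put $G:=\sum_\om G_V(\cdot,\om)$, summed over the critical points in $V$ with multiplicity. The metric $e^{-G}\rho$ has curvature at most $-1$, and vanishes to the same order as $df$. Take the maximum of its images under the branches of $f^{-1}:f(V)\to V$. This is a continuous metric on $f(V)$ with curvature at most $-1$ in the sense of distributions. By Ahlfors' lemma it is at most $\rho$. Hence $u:=G+\log|df|$ satisfies $0\leq u\leq G$. Since $\Delta u=-\delta$, the Riesz decomposition gives
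$$\frac1{2\pi}\int_VG_V(\cdot,w)\,\delta(w)\,dA(w)\leq G.$$
Integrate against the equilibrium measures of an exhaustion of $V$ by smooth compact sets. Their potentials increase to $1$. So $\frac1{2\pi}\int_V\delta\,dA$ is at most the number of critical points in $V$.

(ii) Along a minimizing geodesic ray from $z$ we can place disjoint balls of radius $\sigma/2$ at intervals of length $\sigma$. By the area bound, one of the first $C$ of them contains a point where $\delta\leq1/4$. Now use the gradient bound.

(iii) By (ii), the lifts $\tilde f$, for all $z$ and all $f$ with $s(f)\geq\sigma$, form a normal family with no constant limit. If $\dist(z,\sC)\geq x$, then $\tilde f'$ has no zero in $B(0,x)$. By Hurwitz's theorem $|\tilde f'(0)|$ is bounded below. So $\tilde f$ is injective on a ball of definite radius. The same holds for $f$, since balls of radius $\sigma/2$ are embedded.
\end{proof}

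\begin{pro}\label{harm}
Let $\|v\|_f\leq1$. There is a quasiconformal field $\xi$ which solves \eqref{eq} on $J$, is smooth on $\Om$, and has the following properties. The differential $\mu:=\db\xi$ satisfies $\|\mu\|_\infty\leq6$, and $f^*\mu=\mu$ almost everywhere on $J$. If
$$e:=\xi\circ f-df\cdot\xi-v,\qquad m:=|e|+\delta,$$
then $m\leq C$ on $\Om$, and $\sum_{z\in Z}m(z)\leq C(d,\sigma,\ep)$ for every $\ep$-separated set $Z\subset\Om$.
\end{pro}
\begin{proof}
Take a solution $\xi_0$ with $\|\db\xi_0\|_\infty\leq2$. On $\Om$, the Bergman projection of $\db\xi_0$ is a harmonic Beltrami differential $\bar q/\rho^2$, with $q$ holomorphic, of norm at most $6$. It differs from $\db\xi_0$ by an infinitesimally trivial differential, that is, by $\db$ of a quasiconformal field vanishing on $J$ \cite{GL,Ast}. Correcting $\xi_0$ by this field, we get a solution $\xi$ with $\mu=\bar q/\rho^2$ on $\Om$.

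We first check that $K:=\sup_\Om|e|$ is finite. Away from the critical points, the vector field
$$Y:=(df)^{-1}e$$
vanishes on $J$ and satisfies $\db Y=f^*\mu-\mu$. Near a critical point it is the sum of a quasiconformal field and a meromorphic field. There is no pole at a critical point in $J$, because $J$ is perfect. Multiply $Y$ by a cutoff function which vanishes near $\sC$ and equals $1$ near $J$, and apply Lemma \ref{astorg}. We see that $f^*\mu=\mu$ almost everywhere on $J$, and that $|Y|$ is bounded outside a compact subset of $\Om$. Hence $K<\infty$.

We now compute in disc coordinates centered at $z$ and $f(z)$. The bundle $f^*T\Om$ has the weight $h=(\rho\circ f)^2$ and the connection $D=h^{-1}\partial h$. We have
$$\db e=\overline{f'}\,\mu\circ f-f'\mu.$$
The product of $h$ with the first term is $\overline{f'\cdot q\circ f}$, so $D$ kills that term. Since $\partial\rho$ and $\partial h$ vanish at the origin, there
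$$D\db e=-\mu f'',\qquad \partial\db\log h=2|df|^2,\qquad\Delta=\partial\db.$$
For any smooth section,
$$\partial\db|e|^2=|De|^2+|\db e|^2+2\re\langle D\db e,e\rangle+(\partial\db\log h)|e|^2,$$
and $2\bigl|\partial|e|\bigr|^2\leq|De|^2+|\db e|^2$. By \eqref{second}, $|D\db e|\leq24\delta$ at the origin. We obtain
\begin{equation}\label{bochner}
\Delta|e|\geq|df|^2|e|-24\delta.
\end{equation}
This holds where $e\neq0$. Using $(|e|^2+\eta^2)^{1/2}$ with $\eta\to0$, it holds on $\Om$ in the sense of distributions. Thus $(1-\Delta)|e|\leq(K+24)\delta$.

On the universal cover, $\mathcal R:=(1-\Delta)^{-1}$ is convolution with a positive radial kernel of mass one. Since $|e|$ is bounded, the maximum principle gives $|e|\leq(K+24)\mathcal R\delta$. By Lemma \ref{area}(ii), $\mathcal R\delta\leq1-c$. Hence $K\leq(K+24)(1-c)$, and $K\leq C$. The kernel of $\mathcal R$ on $\Om$ is symmetric, so $\int\mathcal R\delta\,dA=\int\delta\,dA$. Therefore $\int_\Om m\,dA\leq C$.

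Finally, $\Delta|e|\geq-24\delta$, and $\delta$ varies by a bounded factor on balls of radius $1$. So $m(z)$ is at most a constant times the integral of $m$ over $B(z,\min(\ep,\sigma)/2)$. These balls are disjoint for $z\in Z$.
\end{proof}

\section{The critical discs and the thin part}\label{3}
By the Schwarz lemma, for $\om\in\sC$ and $k\geq1$,
\begin{equation}\label{square}
\dist(f^kz,f^k\om)\leq\dist(z,\om)^2\qquad\text{if }\dist(z,\om)\leq1.
\end{equation}

\begin{lem}\label{gap}
There is $r$ with $c\leq r\leq10^{-4}\sigma$ such that
$$\dist(f^k\om',\om)\notin[r/100,100r]\qquad\text{for all }\om,\om'\in\sC,\ k\geq0.$$
\end{lem}
\begin{proof}
Let $x\leq\sigma/100$. Suppose that $f^k\om'$ and $f^{k+q}\om'$ both lie in $B(\om,x)$, with $q\geq1$. By \eqref{square}, $f^q(B(\om,2x))$ has diameter at most $8x^2$. It contains $f^{k+q}\om'$, so it is relatively compact in the disc $B(\om,2x)$. Hence it contains an attracting periodic point, which is the only periodic point in the Fatou component of $\om$.

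So all visits of the orbit of $\om'$ to $B(\om,x)$, except the first, are within $8x^2$ of a single point. The distances in the statement which are less than $x$ are therefore covered by $2(2d-2)^2$ intervals of length $16x^2$. If $x$ is small in terms of $d$, some interval $[r/100,100r]\subset[x^{3/2},x)$ misses all of them.
\end{proof}

Choose a maximal subset $\{\om_j\}$ of $\sC$ with mutual distances greater than $100r$. Every point of $\sC$ is within $r/100$ of some $\om_j$. Put
$$N_j:=B(\om_j,r),\quad N_j^0:=B(\om_j,r/4),\quad N_j':=B(f\om_j,r/100),\quad N:=\bigcup_jN_j.$$
We call the discs $N_j^0$ the \emph{cores}. By \eqref{square}, $f(B(\om_j,2r))\subset B(f\om_j,r/1000)$. By Lemma \ref{gap},
\begin{equation}\label{nest}
\text{each }f^k(N_j'),\ k\geq0,\text{ is contained in a core or disjoint from }\overline N.
\end{equation}
Using Lemma \ref{area}(iii), fix $\ep$ with $c\leq\ep\leq r/1000$ such that $f$ is injective on $B(z,4\ep)$ whenever $\dist(z,\sC)\geq r/4$.

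For $z\in\Om$ put
$$\iota(z):=\inf_{p\geq1}\dist(z,f^pz).$$
This function is infinite on non-periodic components and $2$-Lipschitz on periodic ones, and $\iota\circ f\leq\iota$. We call $z$ \emph{thin} if $\iota(z)<\ep$.

Suppose that $z\in B(\om_j,2r)$ is thin, say $\dist(z,f^pz)<\ep$. By \eqref{square}, $\dist(z,f^p\om_j)<r/500$. By Lemma \ref{gap}, $\dist(f^p\om_j,\om_j)<r/100$. So $f^p(N_j^0)\Subset N_j^0$, and we have shown:
\begin{equation}\label{thincore}
\begin{gathered}
\text{if }B(\om_j,2r)\text{ contains a thin point }z,\text{ then }z\in N_j^0,\\
\text{and }N_j^0\text{ contains an attracting periodic point.}
\end{gathered}
\end{equation}
Call a cycle of Fatou components \emph{free} if none of its thin points lies in $\bigcup_jB(\om_j,2r)$. Let $S$ be the set of thin points of the free cycles, and let $S_0:=S\cap\{\iota<\ep/3\}$. Both sets are open and forward invariant.

\begin{lem}\label{thin}
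\begin{enumerate}
\item[(i)] The map $f$ is injective on $S$.
\item[(ii)] Every orbit in $\Om$ enters $N\cup S_0$. The points of the orbit before the first entry are $\ep/3$-separated.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $z,z'\in S$ with $fz=fz'$. Choose $p,q\geq1$ with $\dist(z,f^pz)<\ep$ and $\dist(z',f^qz')<\ep$. The point $w:=f^{p+q}z=f^{p+q}z'$ is within $\ep$ of $f^pz'=f^pz$. So it is within $2\ep$ of $z$, and likewise of $z'$. Thus $z'\in B(z,4\ep)$, and $z=z'$ by the choice of $\ep$.

(ii) By Sullivan's theorem, the orbit $z_k=f^kz$ reaches a cycle of attracting basins, parabolic basins or rotation domains. In each case $\iota(z_k)\to0$. If the cycle is free, the orbit enters $S_0$. Otherwise it enters a core, by \eqref{thincore}.

Let $l$ be the first entry time. Suppose that $\dist(z_i,z_{i+q})<\ep/3$, with $q\geq1$ and $i+q<l$. Since $z_i\notin S_0$, the cycle is not free, so $z_l\in N_j$ for some $j$. As $f$ does not increase distances, $\dist(z_{l-q},z_l)<\ep/3$. Then $z_{l-q}$ is a thin point of $B(\om_j,2r)$. It lies in $N$ by \eqref{thincore}, contrary to the choice of $l$.
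\end{proof}

\begin{pro}\label{push}
Let $v$ and $\xi$ be as in Proposition \ref{harm}. There is a quasiconformal field $\zeta$ vanishing on $J$, with $\|\db\zeta\|_\infty\leq C$, such that $\xi+\zeta$ solves \eqref{eq} on $S_0$.
\end{pro}
\begin{proof}
We need $f^*\zeta-\zeta=-Y$ on $S_0$, where $Y=(df)^{-1}e$. By Lemma \ref{area}(iii), $|Y|\leq Cm$ outside $N$.

On the free cycles, let $\chi$ be the piecewise linear function of $\iota$ which equals $1$ for $\iota\leq\ep/3$ and $0$ for $\iota\geq2\ep/3$. Put $\chi=0$ on the other components. Then $\chi\circ f\geq\chi$, $|\nabla\chi|\leq C$, and the support of $\chi$ in $\Om$ is contained in $S$. Let $f_*$ denote push-forward by the injective map $f|_S$, extended by zero outside $f(S)$. Since $f:\Om\to\Om$ is proper, the fields
$$\zeta_l:=-\sum_{k=1}^lf^k_*(\chi Y)$$
are locally Lipschitz on $\Om$. Each of them is bounded, because $|df|\leq1$. On $S$ we have
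\begin{equation}\label{rec}
f^*\zeta_{l+1}=\zeta_l-\chi Y.
\end{equation}

Let $w\in S$, and let $w=w_0,w_1,\dots,w_{l'}$ be its backward orbit in $S$, continued as far as possible subject to $l'\leq l$. Let $\nu_k$ be the value of $f_*^k\mu$ at $w$. Since $\db Y=f^*\mu-\mu$, for almost every $w$,
$$|\db\zeta_l(w)|\leq\Bigl|\sum_{k=1}^{l'}\chi(w_k)(\nu_{k-1}-\nu_k)\Bigr|+\sum_{k=1}^{l'}|Y\,\db\chi|(w_k).$$
The numbers $\chi(w_k)$ are non-increasing and $|\nu_k|\leq6$. By Abel summation the first term is at most $12$. Only the points with $\iota(w_k)\geq\ep/3$ contribute to the second term. These points are $\ep/3$-separated, by the definition of $\iota$. So this term is at most $C$, by Proposition \ref{harm}.

Hence $\|\db\zeta_l\|_\infty\leq C$. By Lemma \ref{astorg}, $\zeta_l$ extends by zero to a quasiconformal field, and $|\zeta_l|\leq C$ independently of $l$. Such fields form a compact family. Let $\zeta$ be a limit of a subsequence of the averages $\frac1l(\zeta_1+\dots+\zeta_l)$. By \eqref{rec}, $f^*\zeta-\zeta=-\chi Y$ on $S$.
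\end{proof}

\section{Proof of Theorem \ref{main1}}\label{4}
Apply Propositions \ref{harm} and \ref{push} to each $v_i$. For $t\in\C^n$, let $v_t,\xi_t,e_t,\zeta_t$ be the corresponding linear combinations. For an object depending holomorphically on $t$, a dot denotes the linear term of its Taylor series at $t=0$. We shrink the polydisc $|t|<c$ finitely many times.

We shall construct a vector field $X_t$, linear in $t$, which solves \eqref{eq} for $v_t$ outside $N$. It is enough to prescribe $X_t$ on $N$ and on $S_0$. Equation \eqref{eq} then determines $X_t(z)$ from the value at the first entry point $f^lz\in N\cup S_0$. Explicitly, at $z$,
$$X_t-\xi_t=\sum_{k<l}(f^k)^*\bigl((df)^{-1}e_t\bigr)+(f^l)^*(X_t-\xi_t).$$
Outside $N$ we have $|df|\geq c$, so $|df|^{-1}\leq\exp(C\delta)$. By Lemma \ref{thin}(ii) and Proposition \ref{harm}, $|df^k(z)|\geq c$ for all $k\leq l$, and
\begin{equation}\label{pull}
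|X_t-\xi_t|(z)\leq C|t|+C|X_t-\xi_t|(f^lz).
\end{equation}

\medskip
\noindent\emph{Step 1: the field near the critical values.}
We use disc coordinates centered at $\om_j$ and $f(\om_j)$. Subtracting from $\xi_t$ the Cauchy transform of $\db\xi_t|_{B(\om_j,2r)}$, we get a holomorphic field $a_{j,t}$ on $B(\om_j,2r)$ with $|a_{j,t}-\xi_t|\leq C|t|$. Set
$$X_t:=\xi_t+\zeta_t\ \text{ on }S_0,\qquad X_t:=a_{j,t}\ \text{ on }N_j^0.$$
By \eqref{nest}, this already determines $X_t$ on every $N_j'$. If an iterate of $N_j'$ lies in a core, then $X_t$ is holomorphic on $N_j'$. Otherwise $X_t$ is locally obtained by pulling back from $S_0$. In both cases, by \eqref{pull}, both $|\db X_t|$ and $|X_t-\xi_t|$ are at most $C|t|$ on $N_j'$.

\medskip
\noindent\emph{Step 2: surgery on the critical discs.}
Fix $j$ and write $a_t=a_{j,t}$. In the coordinate plane containing $N_j'$, let $u_t(y)=y+O(1/y)$ be the quasiconformal map with Beltrami coefficient $\db X_t$ on $N_j'$ and $0$ elsewhere. It is holomorphic in $t$, and $|u_t(y)-y|\leq C|t|$ on $N_j'$. The field $b_t:=X_t-\dot u_t$ is holomorphic on $N_j'$, and $|b_t-\xi_t|\leq C|t|$. On $B(\om_j,2r)$ put
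$$\eta_t:=v_t+f'a_t-b_t\circ f=-e_t+f'(a_t-\xi_t)-(b_t-\xi_t)\circ f.$$
The first expression shows that $\eta_t$ is holomorphic, and the second that $|\eta_t|\leq C|t|$. Let $P_t:=f+\eta_t$.

On the annulus $A:=\{r/2\leq\dist(z,\om_j)\leq3r/2\}$ we have $|f'|\geq c$. By the implicit function theorem, for $|t|<c$ and $z\in A$ the equation
\begin{equation}\label{theta}
P_t(\theta_t(z))=u_t(f(z))
\end{equation}
has a solution $\theta_t(z)$, holomorphic in $t$, with $|\theta_t(z)-z|\leq C|t|$. If $\theta_t(z)=\theta_t(z')$, then $f(z)=f(z')$ and $\dist(z,z')<4\ep$, so $z=z'$. Put $\theta_t=\mathrm{id}$ on $\overline{N_j^0}$. We obtain a holomorphic motion of $A\cup\overline{N_j^0}$ over $\D^n_c$.

We now use the theorem of Bers and Royden \cite{BR}, in the form given by Sugawa \cite{Sug} and Mitra \cite{Mit}. A holomorphic motion of a closed set over the unit ball of a complex Banach space extends, over the ball of radius $1/3$, to a motion of the sphere by quasiconformal maps whose Beltrami coefficients depend holomorphically on the parameter. So we may extend $\theta_t$ to the sphere. Its Beltrami coefficient $\nu_t$ is holomorphic in $t$ and vanishes on the core. The domain $\theta_t(N_j)$ is the side of $\theta_t(\partial N_j)$ containing the core, so it lies in $B(\om_j,2r)$. By the Cauchy estimates, $|\dot\theta_t|$ and $|\db\dot\theta_t|=|\dot\nu_t|$ are at most $C|t|$ on $N_j$.

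On $N_j$ define
$$X_t:=a_t+\dot\theta_t,\qquad g_t:=u_t^{-1}\circ P_t\circ\theta_t.$$
This definition of $X_t$ agrees with Step 1 on the core. The map $g_t$ is well defined, with values in $N_j'$, because $f(B(\om_j,2r))\subset B(f\om_j,r/1000)$ and $|t|$ is small. By \eqref{theta}, $g_t=f$ on $A\cap N_j$. The linear term of \eqref{theta} is $\eta_t+f'\dot\theta_t=\dot u_t\circ f$, that is,
$$f'(a_t+\dot\theta_t)=X_t\circ f-v_t.$$
So $X_t$ solves \eqref{eq} on $A\cap N_j$.

\medskip
\noindent\emph{Step 3: the global family.}
The field $X_t$ is now defined on $\Om$, and it solves \eqref{eq} on an open neighborhood of $\Om\setminus N$. By induction on the entry time it is locally quasiconformal. Almost everywhere, $\db X_t$ is the pull-back of its value at the first entry point, so it is bounded. By \eqref{pull}, $|X_t-\xi_t|$ is bounded. Put $X_t:=\xi_t$ on $J$. By Lemma \ref{astorg}, $X_t$ is quasiconformal on $\P^1$, and $\db X_t=\db\xi_t$ almost everywhere on $J$.

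Put $g_t:=f$ outside $N$. Then $g_t$ is a quasiregular map of degree $d$ which depends continuously on $t$, and $g_t(\Om)\subset\Om$. Define $\mu_t$ to be $\nu_t$ on each $N_j$, to be $\db X_t$ on $J\cup S_0$, and elsewhere to be the pull-back of its value at the first entry point. Then $\mu_t$ is holomorphic in $t$, $\|\mu_t\|_\infty\leq C|t|$, and $\dot\mu_t=\db X_t$.

We claim that $g_t^*\mu_t=\mu_t$. Outside $N$ this follows from the definition and from Propositions \ref{harm} and \ref{push}. By \eqref{nest}, and since $\nu_t$ vanishes on the cores, $\mu_t=\db X_t$ on $N_j'$. This is the Beltrami coefficient of $u_t$. So on $N_j$ the form $g_t^*\mu_t$ is the Beltrami coefficient of $u_t\circ g_t=P_t\circ\theta_t$, which is $\nu_t$. The claim follows.

Let $w_t$ solve the Beltrami equation for $\mu_t$, with $w_0=\mathrm{id}$ and holomorphic dependence on $t$. After composing with a holomorphic family of M\"obius maps, we have $\dot w_t=X_t$. Then $f_t:=w_t\circ g_t\circ w_t^{-1}$ belongs to $\Rat_d$, is continuous in $t$, and satisfies
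\begin{equation}\label{conj}
f_t\circ w_t=w_t\circ f\qquad\text{on }J.
\end{equation}
Evaluation at $2d+1$ distinct points is a local coordinate on $\Rat_d$. So \eqref{conj} and the implicit function theorem show that $f_t$ is holomorphic in $t$. Differentiating \eqref{conj} gives $\dot f_t=v_t$ on $J$, hence everywhere.

The open set $w_t(\Om)$ is forward invariant, so it lies in the Fatou set of $f_t$. Near $J$ we have $g_t=f$. So $w_t$ sends repelling periodic points to repelling periodic points, and $w_t(J)\subset J(f_t)$. Therefore $J(f_t)=w_t(J)$, and the family is stable. \qed

\section{Proof of Theorem \ref{main2}}\label{5}
We first record the properties of $s$ that we need. The first is a locally uniform version of the uniform perfectness of Julia sets \cite{MR}, with the usual proof.

\begin{lem}\label{systole}
The function $s$ has a positive lower bound on each compact subset of $\Rat_d$. If $f$ and $g$ are at Kobayashi pseudodistance at most $R$ in a marked stable component, then $s(g)\geq e^{-2R}s(f)$.
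\end{lem}
\begin{proof}
Julia sets are perfect, so $\Om$ has no cusps and $s$ is the infimum of the lengths of the simple closed geodesics. Suppose that $f_k\to f$, and that $\Om(f_k)$ contains a simple closed geodesic $\alpha_k$ of length tending to $0$. The sets $J(f_k)$ contain three points which stay apart. By the Schwarz lemma, the spherical diameter of $f_k^l(\alpha_k)$ tends to $0$ uniformly in $l$. Let $B_k$ be the small disc bounded by $\alpha_k$; it meets $J(f_k)$. Let $L$ be a common Lipschitz constant of the $f_k$, and fix $x>0$ much smaller than $1/L$. The first iterate of $B_k$ of diameter greater than $x$ has diameter at most $Lx$. But the diameter of its boundary tends to $0$, which is impossible.

For the second statement, apply S{\l}odkowski's theorem along a chain of discs. For every $K>e^{2R}$ it gives a $K$-quasiconformal map sending $J(f)$ to $J(g)$. Such a map changes the lengths of closed geodesics by a factor at most $K$.
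\end{proof}

Let $U$ be a marked stable component, and $n=2d-2$. By the $\lambda$-lemma, $\|v\|_f\leq\kappa_U(v)$. By transversality to the conjugacy classes, $\|\cdot\|_f$ is a norm on $T_fU$. The solution of \eqref{eq} on $J$ is unique, since it is determined at the repelling periodic points. The next proposition is our substitute for the Bers embedding.

\begin{pro}\label{chart}
Let $f\in\tilde U$ with $s(f)\geq\sigma$. There are holomorphic maps
$$\Psi:(\D^n_c,0)\to(\tilde U,f),\qquad\Phi:(\tilde U,f)\to(\D^n_6,0),$$
with $c=c(d,\sigma)$, such that $\Phi\circ\Psi$ is injective, $d(\Phi\circ\Psi)_0=\mathrm{id}$, $|\Phi\circ\Psi(t)|\geq|t|/2$, and
$$|t|\leq\|d\Psi_0(t)\|_f\leq n|t|.$$
\end{pro}
\begin{proof}
By Auerbach's lemma there is a basis $v_1,\dots,v_n$ of $T_fU$ consisting of unit vectors whose dual functionals $\ell_i$ also have norm one.

For a finite set $E\subset J$, let $\Teich(E)$ be the Teichm\"uller space of $\P^1\setminus E$. A stable family through $f$ over a simply connected base moves $E$ holomorphically. It therefore has a holomorphic classifying map to $\Teich(E)$. The derivative of this map at $f$ sends $v$ to a vector $\tau(v)$, namely the class of $\xi|_E$, where $\xi$ solves \eqref{eq} on $J$. The Teichm\"uller norm of $\tau(v)$ is the infimum of $\|\db\xi'\|_\infty$ over the quasiconformal fields with $\xi'=\xi$ on $E$. By compactness of such fields, it increases to $\|v\|_f$ as $E$ increases to a dense subset of $J$. By Dini's theorem we can fix $E$ with $\|\tau(v)\|\geq\frac12\|v\|_f$ for all $v\in T_fU$.

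Let $\beta$ be the Bers embedding of $\Teich(E)$ centered at the base point. Its image lies in the ball of radius $6$, and the Ahlfors--Weill section gives $\|d\beta(\tau(v))\|\geq2\|\tau(v)\|\geq\|v\|_f$; see \cite{GL}. By the Hahn--Banach theorem there are functionals $L_i$ of norm at most one with $L_i(d\beta(\tau(v)))=\ell_i(v)$. Let $F:=(L_i\circ\beta)_i:\Teich(E)\to\D^n_6$. Define $\Phi$ as the composition of $F$ with the classifying map of $\tilde U$.

Let $(f_t)$ be the family given by Theorem \ref{main1} for $v_1,\dots,v_n$, and let $F_1$ be the composition of $F$ with its classifying map. Then $F_1$ is bounded by $6$, and its derivative at $0$ is the identity. After reducing $c$ by a definite amount, the Cauchy estimates show that $F_1$ is an injective immersion with $|F_1(t)|\geq|t|/2$.

It follows that no non-zero tangent vector to the family is tangent to a conjugacy class. Indeed, along such a vector the motion of the Julia set would be M\"obius to first order, and $dF_1$ would vanish. So $(t,M)\mapsto Mf_tM^{-1}$ is a local biholomorphism from $\D^n_c\times\mathrm{PGL}_2(\C)$ to $\Rat_d$, and every $f_t$ is a stable map. Marking and normalizing the fixed points gives a map $\D^n_c\to U$ with partial derivatives $v_i$ at $0$. Let $\Psi$ be its lift to $\tilde U$. Then $\Phi\circ\Psi=F_1$, and the last inequalities follow from the choice of the basis.
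\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Proposition \ref{chart} gives $\kappa_U(v)\leq c^{-1}\|v\|_f$ and $\gamma_{\tilde U}(v)\geq(6n)^{-1}\|v\|_f$.

For $0<x\leq c/2$, the set $\Psi(\D^n_x)$ is a relatively compact neighborhood of $f$ in $\tilde U$, and $|\Phi|\geq x/2$ on its boundary. Kobayashi balls are connected and $\Phi$ does not increase Kobayashi distances. So this set contains the ball of radius $x/20$ about $f$. Balls in $U$ are the images of balls in $\tilde U$. Letting $x\to0$, we see that $U$ is Kobayashi hyperbolic. Taking $x=c/2$, we see that the ball of radius $c/40$ about $f$ is relatively compact in $U$. By Lemma \ref{systole}, $s$ is bounded below along a Cauchy sequence, so the same $c$ works for all its terms. Hence the sequence converges.
\end{proof}

\section{Proof of Theorems \ref{main3} and \ref{main4}}\label{6}
\begin{proof}[Proof of Theorem \ref{main3}]
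Milnor \cite[\S9]{Mil} proved that a hyperbolic component with connected Julia sets, in the moduli space of maps with marked fixed points, is a topological cell. So $H$ is its own universal cover, and we may take $\sigma=1$. Theorem \ref{main2} gives the bounds for $\gamma_H$ and $\kappa_H$.

\smallskip
\emph{Carath\'eodory balls.} Fix $f\in H$, and let $h_g:J\to J(g)$, $g\in H$, be the holomorphic motion. Let $g_k$ be a sequence at bounded Carath\'eodory distance from $f$. The cross-ratio of any four moving points maps $H$ to $\C\setminus\{0,1\}$, and lifts to a map $H\to\D$. So the maps $h_{g_k}$ move all cross-ratios by a uniformly bounded hyperbolic distance. Conjugate the $g_k$ so that $h_{g_k}$ fixes three given points of $J$. As in the proof of the $\lambda$-lemma \cite{MSS}, a subsequence of $h_{g_k}$ converges uniformly to an injective map $h$.

Each point of $J$ has $d$ distinct preimages. The map $g_k$ is determined by the images under $h_{g_k}$ of two fibers of $f$ and of one more point with its value. Hence $g_k$ converges to some $g\in\Rat_d$, and $g\circ h=h\circ f$. Every point of $h(J)$ has $d$ distinct preimages in $h(J)$. So $h(J)$ is completely invariant, contains $J(g)$, and contains no critical point. A cycle of $g$ in $h(J)$ is the limit of the continuations of a repelling cycle of $f$. The reciprocal of the multiplier of that cycle is a holomorphic function $H\to\D$, so it stays in a compact subset of $\D$ along $g_k$. Thus all cycles in $J(g)$ are repelling.

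A rational map with no parabolic cycle and no critical point in its Julia set is hyperbolic. So $g$ is hyperbolic, and a subsequence of $g_k$ converges in $H$. This proves that closed Carath\'eodory balls are compact.

Consequently
$$u:=\sup\{|\phi|:\phi:H\to\D\text{ holomorphic},\ \phi(f)=0\}-1$$
is a negative continuous plurisubharmonic exhaustion, and $H$ is hyperconvex. Since $H$ immerses in the affine variety $\Rat_d$, it also has a non-negative strictly plurisubharmonic function. Adding it to $-\log(-u)$ shows that $H$ is Stein.

\smallskip
\emph{The Bergman metric.} By Proposition \ref{chart}, $z=\Phi$ identifies a neighborhood $Q$ of $f$ with a polydisc of definite radius. In this coordinate $\|\cdot\|_f$ is comparable to the Euclidean norm. Let $\chi$ be a cutoff function supported in $Q$ and equal to $1$ near $f$. Let $\alpha=p(z)\,dz_1\wedge\dots\wedge dz_n$, where $p$ is affine with coefficients bounded by $1$. The weight
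$$\varphi:=(n+1)\log\textstyle\sum|\Phi_i|^2+\sum|\Phi_i|^2$$
is plurisubharmonic and bounded above on $H$, and its Levi form on $Q$ is at least the Euclidean one. By the $L^2$ estimate for $(n,1)$-forms \cite{Dem}, the equation $\db\alpha'=\db\chi\wedge\alpha$ has a solution with $\int_H|\alpha'|^2e^{-\varphi}\leq C$. Then $\alpha'$ vanishes to second order at $f$. So $\chi\alpha-\alpha'$ is a holomorphic $n$-form on $H$, of norm at most $C$, with the same $1$-jet at $f$ as $\alpha$.

Together with the Cauchy estimates on $Q$, this shows that the Bergman kernel $K$ and the Bergman metric $g_B$ are comparable at $f$ to $1$ and to the Euclidean metric. It also shows that all derivatives of $\log K$ are uniformly bounded on a smaller polydisc of definite radius. In particular $g_B$ is equivalent to $\kappa_H$, hence complete, and it has bounded geometry.

\smallskip
\emph{The K\"ahler--Einstein metric.} The function $\log(K/\det g_B)$ is bounded with all its derivatives in these charts. By Cheng and Yau \cite[Theorem 4.4]{CY}, the equation $\det(g_B+\partial\db\psi)=e^\psi K$ has a solution for which $g_B+\partial\db\psi$ is a complete K\"ahler metric. Its Ricci curvature is $-1$. Yau's Schwarz lemma \cite{Yau}, applied to $\Phi$, bounds this metric below at $f$. The Schwarz lemma for volume forms, applied to $\Psi$, bounds its determinant above. Both bounds depend only on $d$, which completes the proof.
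\end{proof}

\begin{pro}\label{puncture}
Let $H$ be a marked hyperbolic component with disconnected Julia sets. There is a holomorphic map $\D\setminus\{0\}\to H$ along which $s$ tends to $0$ at the puncture.
\end{pro}
\begin{proof}
Choose $f\in H$ with no superattracting cycle. Some Fatou component is multiply connected. On the basin of the cycle which attracts it, take a K\oe nigs function $\phi$, with $\phi\circ f=\lambda\phi$ and $0<|\lambda|<1$. Choose a closed round annulus $R$ centered at $0$, of logarithmic width $a$, such that the annuli $\lambda^kR$, $k\in\Z$, are disjoint and miss the $\phi$-images of the critical points. Let $\sA$ be the set of components of their preimages under $\phi$. Each $A\in\sA$ is an annulus covering its image with a finite degree $k_A$.

Some $A\in\sA$ separates $J$. Indeed, take linearizing discs around the cycle bounded by core curves of annuli of $\sA$. A loop in the basin which separates $J$ lies in a component of some iterated preimage of these discs. One of the boundary curves of this component also separates $J$.

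For $\re\tau>0$, let $\mu_\tau$ be $\frac{\tau-1}{\tau+1}\frac{d\bar y}{dy}$ in the coordinate $y=\log\phi$ on each $A\in\sA$, and $0$ elsewhere. It is invariant, and defines a holomorphic family $f_\tau\in H$ with $f_1=f$. The moduli of the annuli are multiplied by $\re\tau$. So $s(f_\tau)\to0$ as $\re\tau\to\infty$. It remains to show that $f_\tau$ has a non-zero imaginary period.

Take a union $K_0$ of small closed linearizing discs around all attracting periodic points, with $f(K_0)\subset\operatorname{int}K_0$, whose boundary misses the annuli of $\sA$ and the critical orbits. Let $K$ be an iterated preimage of $K_0$ which contains all critical points, and let $W:=\P^1\setminus K$. Then $f:f^{-1}W\to W$ is a covering. The annuli of $\sA$ in $f^{-1}K$ have bounded degrees $k_A$, and accumulate only at finitely many points.

Let $\Gamma$ be the finite set of non-trivial isotopy classes in $W$ represented by annuli of $\sA$. For $\gamma\in\Gamma$, let $x_\gamma$ be the sum of $1/k_A$ over the annuli in this class. It is finite by the Gr\"otzsch inequality, since $1/k_A$ is proportional to the modulus of $A$. Each annulus of $\sA$ in $W$ either lies in $f^{-1}K$ or covers an annulus of $\sA$ in $W$. Hence
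$$x=b+Mx.$$
Here $b_\gamma\in\mathbb Q$ is the contribution of the annuli in $f^{-1}K$, and $M_{\gamma\gamma'}$ is the sum of the reciprocal degrees of the components of $f^{-1}\gamma'$ isotopic to $\gamma$. This linear system has rational coefficients and a real solution, so it has a rational solution $x'$. Choose an integer $q\geq1$ such that $k_A$ divides $q$ for all $A\subset f^{-1}K$, and $qx'_\gamma\in d!\,\Z$ for all $\gamma$.

We define a quasiconformal homeomorphism $D_0$. On each $A\subset K$ it is the shear $y\mapsto y+2\pi iq\,(\re y-\min_A\re y)/a$, which is the $(q/k_A)$-th power of a Dehn twist. It is the identity on the rest of $K$. On $W$ it is a smooth multitwist with exponent $qx'_\gamma$ about $\gamma$.

By the choice of $q$, there is a lift $D_1$ with $f\circ D_1=D_0\circ f$ which is the identity off the preimages of the twisting annuli. It equals $D_0$ on $K$. In $W$ its exponents are $qb+qMx'=qx'$. So $D_1$ is isotopic to $D_0$ relative to $K$. Lifting this isotopy repeatedly gives uniformly quasiconformal maps $D_k$ with $f\circ D_{k+1}=D_k\circ f$, and $D_{k+1}=D_k$ on $f^{-k}K$. They converge to a quasiconformal homeomorphism $D$ commuting with $f$.

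On $K$ we have $D^*\mu_\tau=\mu_{\tau+2\pi iq/a}$. By invariance this holds on $\Om$, and $J$ has zero area. Some power $D^l$ fixes every fixed point of $f$. Then $f_{\tau+2\pi ilq/a}=f_\tau$ as marked maps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
By Theorem \ref{main3}, (i) implies the other conditions. Suppose that (i) fails, and consider the punctured disc of Proposition \ref{puncture}. By Lemma \ref{systole}, it leaves every compact subset of $\sM_d$ at the puncture. Bounded holomorphic functions extend across the puncture. So the image of a radius has finite Carath\'eodory length near $0$, and yields a Cauchy sequence with no limit. Hence (ii) fails. Since $\kappa_H$ is complete, (iv) fails too. A negative plurisubharmonic exhaustion would give a subharmonic function on $\D$ with a strict maximum at $0$, so (iii) fails. The arguments for (ii) and (iii) apply equally to the image $H/G$ of $H$ in $\sM_d$, where $G$ is a finite group.

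Finally, assume (i), and let $g_k\in H$ leave every compact set. By Theorem \ref{main3} there are holomorphic functions $\phi_k:H\to\D$ with $\phi_k(f)=0$ and $\phi_k(g_k)\to1$. The functions
$$\sum_{\alpha\in G}\frac{1+\phi_k\circ\alpha}{1-\phi_k\circ\alpha}$$
map $H/G$ to the right half-plane. Their values at $f$ stay in a compact subset of it, and their real parts at $g_k$ tend to infinity. So the closed Carath\'eodory balls of $H/G$ are compact. As before, this implies (ii) and (iii).
\end{proof}

\begin{thebibliography}{MSS}
\bibitem[Ast]{Ast} M. Astorg, \emph{The Teichm\"uller space of a rational map immerses into moduli space}, Adv. Math. 313 (2017); arXiv:1406.1464.
\bibitem[ALM]{ALM} A. Avila, M. Lyubich and W. de Melo, \emph{Regular or stochastic dynamics in real analytic families of unimodal maps}, Invent. Math. 154 (2003).
\bibitem[BR]{BR} L. Bers and H. L. Royden, \emph{Holomorphic families of injections}, Acta Math. 157 (1986).
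\bibitem[BH]{BH} B. Branner and J. H. Hubbard, \emph{The iteration of cubic polynomials, I}, Acta Math. 160 (1988).
\bibitem[CM]{CM} C. Cabrera and P. Makienko, \emph{On dynamical Teichm\"uller spaces}, arXiv:0911.5715.
\bibitem[CY]{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. 33 (1980).
\bibitem[Dem]{Dem} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem[DeM]{DeM} L. DeMarco, \emph{Dynamics of rational maps: a current on the bifurcation locus}, Math. Res. Lett. 8 (2001).
\bibitem[Ear]{Ear} C. J. Earle, \emph{On the Carath\'eodory metric in Teichm\"uller spaces}, in Ann. of Math. Stud. 79 (1974).
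\bibitem[GL]{GL} F. Gardiner and N. Lakic, \emph{Quasiconformal Teichm\"uller theory}, Amer. Math. Soc., 2000.
\bibitem[Hei]{Hei} M. Heins, \emph{On a class of conformal metrics}, Nagoya Math. J. 21 (1962).
\bibitem[JX]{JX} Z. Ji and J. Xie, \emph{The moduli space of a rational map is Carath\'eodory hyperbolic}, arXiv:2404.04568.
\bibitem[Kru]{Kru} S. Krushkal, \emph{Strengthening pseudoconvexity of finite-dimensional Teichm\"uller spaces}, Math. Ann. 290 (1991).
\bibitem[LSY]{LSY} K. Liu, X. Sun and S.-T. Yau, \emph{Canonical metrics on the moduli space of Riemann surfaces I, II}, J. Differential Geom. 68 (2004) and 69 (2005).
\bibitem[Mak]{Mak} P. Makienko, \emph{Unbounded components in parameter space of rational maps}, Conform. Geom. Dyn. 4 (2000).
\bibitem[MR]{MR} R. Ma\~n\'e and L. F. da Rocha, \emph{Julia sets are uniformly perfect}, Proc. Amer. Math. Soc. 116 (1992).
\bibitem[MSS]{MSS} R. Ma\~n\'e, P. Sad and D. Sullivan, \emph{On the dynamics of rational maps}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).
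\bibitem[Mc1]{Mc87} C. McMullen, \emph{Families of rational maps and iterative root-finding algorithms}, Ann. of Math. 125 (1987).
\bibitem[Mc2]{Mc94} C. McMullen, \emph{Complex dynamics and renormalization}, Ann. of Math. Stud. 135 (1994).
\bibitem[MS]{MS} C. McMullen and D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics III}, Adv. Math. 135 (1998).
\bibitem[Mil]{Mil} J. Milnor, \emph{Hyperbolic components}, with an appendix by A. Poirier, in Contemp. Math. 573 (2012); arXiv:1205.2668.
\bibitem[Mit]{Mit} S. Mitra, \emph{Teichm\"uller spaces and holomorphic motions}, J. Anal. Math. 81 (2000).
\bibitem[Roy]{Roy} H. L. Royden, \emph{Automorphisms and isometries of Teichm\"uller space}, in Ann. of Math. Stud. 66 (1971).
\bibitem[Slo]{Slo} Z. S{\l}odkowski, \emph{Holomorphic motions and polynomial hulls}, Proc. Amer. Math. Soc. 111 (1991).
\bibitem[Sug]{Sug} T. Sugawa, \emph{The Bers projection and the $\lambda$-lemma}, J. Math. Kyoto Univ. 32 (1992).
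\bibitem[Yau]{Yau} S.-T. Yau, \emph{A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math. 100 (1978).
\bibitem[Ye]{Ye} Z. Ye, \emph{Hyperbolic area of Fatou components and new proofs of no-wandering-domain theorems}, arXiv:2609.23834.
\bibitem[Yeu]{Yeu} S.-K. Yeung, \emph{Geometry of domains with the uniform squeezing property}, Adv. Math. 221 (2009).
\end{thebibliography}
\end{document}
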